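\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\LL{{\mathcal L}}
\def\GG{{\mathcal G}}
\def\PP{{\mathcal P}}
\def\KK{{\mathcal K}}
\def\WW{{\mathcal W}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\vol{\mathrm{vol}}

\begin{document}
\title[Weyl Laws for Zeta Functions of Surface Groups]{Weyl Laws for the Zeta Function of Anti-de Sitter Manifolds and Hitchin Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper finds the asymptotic number of zeros of the Ruelle zeta function for every quasi-Fuchsian anti-de Sitter $3$-manifold, and for every Hitchin representation with its Hilbert length. The number of zeros with $\Re s>0$ and $0<\Im s\leq T$ is asymptotic to $cT^2$, where $2\pi^2c$ is the self-intersection number of the associated geodesic current. No genericity or closeness to the Fuchsian locus is assumed. The result covers all closed convex projective surfaces of genus at least two, and gives a Weyl law for a family of smooth Anosov flows which preserve no volume.
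\end{abstract}
\maketitle

\section{Introduction}

The problem studied in this paper comes from Selberg's theory. Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $g\geq2$. Given a length function $\ell$ on its conjugacy classes, set
\begin{equation}\label{zeta}
\zeta(s)=\prod_{\gamma\ \mathrm{primitive}}\bigl(1-e^{-s\ell(\gamma)}\bigr),\qquad \Re s\gg0 .
\end{equation}
In all cases considered here $\zeta$ continues holomorphically to $\Re s>0$. We count its zeros with multiplicity:
\[
N(T)=\#\{s:\ \zeta(s)=0,\ \Re s>0,\ 0<\Im s\leq T\}.
\]
If $\ell$ is the length function of a hyperbolic metric, these zeros are the points $\frac12+ir$ with $r>0$ and $\frac14+r^2$ an eigenvalue of the Laplacian. Weyl's law then gives \cite{Hejhal}
\begin{equation}\label{selberg}
N(T)\sim(g-1)T^2 .
\end{equation}

We ask what becomes of \eqref{selberg} when $\Gamma$ is deformed into a group of higher rank, where no self-adjoint operator is known to account for the zeros. Meromorphic continuation of such zeta functions, and a zero-free strip next to the leading zero, are due to Pollicott--Sharp \cite{PS} and Delarue--Monclair--Sanders \cite{DMS}; see also \cite{DGM,GLW}. Much less is known about the number of zeros. For resonances of general Anosov flows there are polynomial upper bounds \cite{FT1}, but the lower bounds in strips, for Anosov and Axiom A flows, are sublinear \cite{JZ,JT}. Faure--Tsujii \cite{FT2} proved a Weyl law for isolated bands of resonances of smooth contact Anosov flows. That theory does not cover the examples below, in which the contact form is carried by a Lipschitz manifold and degenerates there.

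The first example is Lorentzian. By Mess \cite{Mess}, quasi-Fuchsian anti-de Sitter $3$-manifolds correspond to pairs $(\rho_1,\rho_2)$ of points in Teichm\"uller space. If $l_1,l_2$ are the two hyperbolic length functions, the closed spacelike geodesics have lengths $\frac12(l_1+l_2)$. Let $\omega_{\rho}$ denote the Liouville current and $i$ Bonahon's intersection form, and put
\[
I(\rho_1,\rho_2)=\frac{i(\omega_{\rho_1},\omega_{\rho_2})}{2\pi^2(g-1)} .
\]
This is Thurston's average stretch of a random geodesic. It is at least $1$, with equality only when $\rho_1=\rho_2$ \cite{Bon}.

\begin{theorem}\label{ads}
For any $\rho_1,\rho_2$ in Teichm\"uller space and $\ell=\frac12(l_1+l_2)$,
\[
N(T)\sim(g-1)\,\frac{1+I(\rho_1,\rho_2)}{2}\,T^2,\qquad T\to\infty .
\]
\end{theorem}

The second example is a Hitchin representation $\rho:\Gamma\to\mathrm{PSL}_d(\RR)$ with its Hilbert length $\log(\lambda_1/\lambda_d)(\rho(\gamma))$, where $\lambda_1>\dots>\lambda_d$ are the moduli of the eigenvalues. For $d=3$ this is twice the length in the Hilbert metric of a convex projective surface. Bridgeman--Canary--Labourie--Sambarino \cite{BCLS2} attach to $\rho$ a Liouville current $\omega_\rho$ and a Liouville volume $\vol_L(\rho)=i(\omega_\rho,\omega_\rho)$.

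\begin{theorem}\label{hitchin}
For any Hitchin representation $\rho$ and $\ell=\log(\lambda_1/\lambda_d)$,
\[
N(T)\sim\frac{\vol_L(\rho)}{2\pi^2}\,T^2,\qquad T\to\infty .
\]
\end{theorem}

Ceki\'c--Paternain \cite[Theorem 1.1]{CP} realize the quasi-Fuchsian flows of Ghys \cite{Ghys} as smooth Anosov thermostats. These have one closed orbit in each nontrivial conjugacy class, with period $\frac12(l_1+l_2)$, and they preserve a volume only if $\rho_1=\rho_2$. Thus we also have:

\begin{corollary}
The Ruelle zeta function of every quasi-Fuchsian thermostat flow satisfies the Weyl law of Theorem \ref{ads}.
\end{corollary}

To our knowledge, neither the asymptotics nor a lower bound of order $T^2$ was known for any of these zeta functions off the Fuchsian locus.

We prove the theorems by deforming to the Fuchsian case and following the zeros. In \S\ref{sec-axis} we show that no zero can leave the right half-plane through $i\RR\setminus\{0\}$. In \S\ref{sec-growth} and \S\ref{sec-count} we show that only $o(T^2)$ zeros cross the line $\Im s=T$, provided the lengths are rescaled correctly along the way. The rescaling determines the constants.

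\section{Review of Hitchin representations}

We collect the geometric facts needed later. Let $S$ be the boundary circle of $\Gamma$, and $\GG$ the set of pairs of distinct points of $S$. For $d=2$, a Hitchin representation is a Fuchsian one.

By Labourie \cite{Lab}, a Hitchin representation $\rho$ has an equivariant H\"older map $(\xi^1,\dots,\xi^{d-1})$ from $S$ to the flag manifold, and flags at distinct points are transverse. The map $\xi=\xi^1$ is a homeomorphism onto a $C^1$ curve with tangent line $\xi^2$. If $l_0$ is a fixed hyperbolic length function, then
\begin{equation}\label{gap}
\log(\lambda_k/\lambda_{k+1})(\rho(\gamma))\geq c\,l_0(\gamma),\qquad 1\leq k<d .
\end{equation}
The dual representation $\rho^*$ is Hitchin, with the dual flags, and we write $\xi^*$ for its curve. The flag map depends real analytically on $\rho$ in a H\"older norm \cite[Theorem 6.1]{BCLS1}. The constants in this section are locally uniform in $\rho$.

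Let $m_\rho$ be arclength on $\xi(S)$, regarded as a measure on $S$. For unit vectors $e\in\xi(x)$ and $e^*\in\xi^*(y)$ set
\[
b_\gamma(x)=-\log|\rho(\gamma)e|,\quad b^*_\gamma(y)=-\log|\rho^*(\gamma)e^*|,\quad\Phi(x,y)=\log|\langle e,e^*\rangle| .
\]
Then $b$ and $b^*$ are cocycles, and on $\GG$
\begin{equation}\label{Phi}
\Phi(\gamma x,\gamma y)=\Phi(x,y)+b_\gamma(x)+b_\gamma^*(y).
\end{equation}

\begin{lemma}\label{positive}
We have $d_xd_y\Phi=k\,dm_\rho(x)\,dm_{\rho^*}(y)$, with $k$ continuous and positive on $\GG$.
\end{lemma}
\begin{proof}
Differentiation in arclength gives $k=\langle e\wedge\dot e,e^*\wedge\dot e^*\rangle/\langle e,e^*\rangle^2$. This is nonzero because $\xi^2(x)$ is transverse to $\xi^{d-2}(y)$, and so it has constant sign. For cyclically ordered $x_0,x_1,y_0,y_1$, its integral over $[x_0,x_1]\times[y_0,y_1]$ is $\Phi(x_1,y_1)+\Phi(x_0,y_0)-\Phi(x_0,y_1)-\Phi(x_1,y_0)$. This tends to $+\infty$ as $y_0\to x_1$.
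\end{proof}

We code $S$ by a Bowen--Series map $f$ \cite{BS}. The circle is divided into finitely many arcs $I_i$, and $f=\gamma_i^{-1}$ on $I_i$ for some $\gamma_i\in\Gamma$. The map is Markov, irreducible and eventually expanding, and it has two further properties \cite{BS,Series,Pol}.
\begin{itemize}
\item[(a)] For all $x$ outside a countable set and all $\gamma\in\Gamma$, the forward $f$-orbits of $x$ and $\gamma x$ meet.
\item[(b)] With finitely many exceptions, prime periodic orbits of the associated subshift correspond bijectively to primitive conjugacy classes.
\end{itemize}
Write $i\to j$ if $I_j\subset f(I_i)$. An admissible word $w=(i_0,\dots,i_n)$ has length $|w|=n$, and we set $\gamma_w=\gamma_{i_0}\cdots\gamma_{i_{n-1}}$ and $I_w=\gamma_wI_{i_n}$. A periodic point with word $w$ corresponds in (b) to the class of $\gamma_w$. We identify the subshift with $S$ off a countable set. The function $\tau_\rho(x)=-b_{\gamma_{i_0}}(fx)$ is H\"older on the subshift and has periods $\log\lambda_1(\rho(\gamma))$.

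\begin{lemma}\label{distortion}
For $x\in I_{i_n}$, the derivative of $\gamma_w$ at $x$ with respect to $m_\rho$ and the norm $\|D\rho(\gamma_w)(\xi(x))\|$ are both comparable to $m_\rho(I_w)$. Moreover $m_\rho(I_w)\leq Ce^{-cn}$ and $b_{\gamma_w}(x)\leq C-cn$.
\end{lemma}
\begin{proof}
The differential is triangular with respect to the filtration $\mathrm{Hom}(\xi^1,\xi^k/\xi^1)$ of the tangent space. The logarithms of its diagonal entries are Birkhoff sums of H\"older functions with periods $\log(\lambda_k/\lambda_1)$, $k\geq2$. The first entry is the derivative along the curve. Extend each word to a periodic one by boundedly many letters and apply \eqref{gap}. This shows that the first entry decays exponentially and dominates the others exponentially, so it is comparable to the norm. It also gives the bound on $b_{\gamma_w}$. Bounded distortion of H\"older sums gives the comparison with $m_\rho(I_w)$.
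\end{proof}

It follows that $f$ has an ergodic invariant probability measure $\mu_\rho$ equivalent to $m_\rho$. It is the equilibrium state of $-\log|f'|$, which has pressure zero \cite{PP}.

\begin{lemma}\label{intersection}
Put $\tau^H_\rho=\tau_\rho+\tau_{\rho^*}$. For $\mu=\mu_\rho$ and for $\mu=\mu_{\rho^*}$,
\[
\frac{\int\tau^H_{\rho'}\,d\mu}{\int\tau^H_\rho\,d\mu}=\frac{i(\omega_\rho,\omega_{\rho'})}{i(\omega_\rho,\omega_\rho)},
\]
and this ratio is real analytic in $(\rho,\rho')$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.3]{BCLS2}, $\omega_\rho$ is the Bowen--Margulis current of the flow with periods $\log(\lambda_1/\lambda_2)(\rho(\gamma))$, and intersection with $\omega_{\rho'}$ is the Hilbert length of $\rho'$. These periods are also those of $\log|f'|$. Periodic orbits equidistribute. Hence, for $\mu=\mu_\rho$, both sides equal the limit as $R\to\infty$ of the ratio of the two total Hilbert lengths of the classes with $\log(\lambda_1/\lambda_2)(\rho(\gamma))\leq R$. Replacing $\gamma$ by $\gamma^{-1}$ exchanges $\rho$ with $\rho^*$ and preserves Hilbert lengths, which gives the case $\mu=\mu_{\rho^*}$. Analyticity follows because equilibrium states depend analytically on H\"older potentials.
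\end{proof}

We treat both theorems in one family. Let $\PP$ be the set of $p=(\rho_1,\rho_2,a_1,a_2)$, where the $\rho_j$ are Hitchin representations in $\mathrm{PSL}_d(\RR)$, $a_j\geq0$ and $a_1+a_2>0$. Call $p$ \emph{positive} if $a_1a_2>0$. Its length function is
\[
\ell(\gamma)=a_1\log\lambda_1(\rho_1(\gamma))+a_2\log\lambda_1(\rho_2(\gamma)).
\]
Theorem \ref{ads} concerns $(\rho_1,\rho_2,1,1)$ with $d=2$, and Theorem \ref{hitchin} concerns $(\rho,\rho^*,1,1)$. From now on a subscript $j$ marks the objects attached to $\rho_j$, and $b,b^*,\Phi,\tau$ denote their combinations with coefficients $a_j$. We also put $m=m_1+m_2$ and $m^*=m_1^*+m_2^*$, where $m_j^*=m_{\rho_j^*}$.

\section{The transfer operator and its determinant}

Let $\Gamma$ act by $(\rho_1,\rho_2)$ on $\mathbb P(\CC^d)\times\mathbb P(\CC^d)$, which has dimension $D=2d-2$, and put $\Xi=(\xi_1,\xi_2)$. Each $\Xi(I_i)$ lies in an affine chart. After refining the partition into cylinders, we can find a norm on each chart, a ball $U_i\supset\Xi(I_i)$ for that norm, and $\kappa<1$, such that
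\begin{equation}\label{contract}
\gamma_i(\overline{U_j})\subset U_i,\qquad\|D\gamma_i\|\leq\kappa\ \text{ on }U_j\qquad(i\to j).
\end{equation}
Indeed, by Lemma \ref{distortion}, for suitable $\kappa_0<1$ and $n_0$ every branch contracts the norms $\sum_{n<n_0}\kappa_0^{-n}\max_{|w|=n}|D\gamma_w(\Xi(x))v|$. Freeze these norms at one point of each cylinder. Take balls of a common small radius about these points, with the cylinders much smaller than that radius.

Condition \eqref{contract} persists under small complex perturbations of the matrices $\rho_j(\gamma_i)$. The functions $b_{\gamma_i}$ extend holomorphically, by using $-\frac12\log\frac{Az\cdot Az}{z\cdot z}$ in place of $-\log|Ae|$. Backward orbits of points in $U_j$ approach the curve exponentially fast, so Lemma \ref{distortion} and Gronwall's inequality give, for real $p$,
\begin{equation}\label{Dw}
\sup_{U_{i_n}}\|D\gamma_w\|\leq C\,m(I_w).
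\end{equation}

Let $H^2(U)$ be the space of square integrable holomorphic functions on $U$. On $\bigoplus_iH^2(U_i)$ define
\[
(\LL(s)u)_j=\sum_{i\to j}e^{sb_{\gamma_i}}\,u_i\circ\gamma_i,\qquad Z(s)=\det(1-\LL(s)).
\]
The operator is trace class, $Z$ is holomorphic in $s\in\CC$ and in the parameters, and \cite{Ruelle}
\begin{equation}\label{trace}
\mathrm{tr}\,\LL(s)^n=\sum_{f^nx=x}\frac{e^{-sS_n\tau(x)}}{\det(1-D\gamma_w(\Xi(x)))} .
\end{equation}
Here $S_n$ is the Birkhoff sum and $w$ is the word of $x$. In particular $Z$ does not depend on the choice of balls, and $Z(s)\to1$ uniformly as $\Re s\to\infty$.

\begin{lemma}\label{same}
The function $\zeta$ is holomorphic in $\Re s>0$, and there it has the same zeros as $Z$, with the same multiplicities.
\end{lemma}
\begin{proof}
The finitely many exceptional factors in (b) have their zeros on $i\RR$, so we may ignore them. By \eqref{Dw} and \eqref{trace}, the series for $\log(Z/\zeta)$ is dominated by $C\sum_ne^{-cn\Re s}\sum_{|w|=n}m(I_w)$, and the inner sum equals $m(S)$.
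\end{proof}

Next we attach a boundary distribution to each zero, as in Pollicott's work on the Fuchsian case \cite{Pol}. We lift $S$ to $\RR$, with period $2\pi$. Integrals against $dF$ are Riemann--Stieltjes integrals of functions of bounded variation against a continuous $F$.

\begin{lemma}\label{boundary}
Suppose $Z(s)=0$ and $\Re s>0$. Then there is a nonconstant continuous function $F$ on $\RR$, with $dF$ periodic, such that
\begin{equation}\label{inv}
d(F\circ\gamma)=e^{sb_\gamma}\,dF\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
\end{lemma}
\begin{proof}
Choose a functional $\nu\neq0$ with $\nu\circ\LL(s)=\nu$. For $u\in H^2(U_{i_0})$ put $\nu_w(u)=\nu(e^{sb_{\gamma_w}}u\circ\gamma_w)$, the function being placed in the summand $i_n$. Then
\[
\nu_w=\sum_j\nu_{wj},\qquad|\nu_w(u)|\leq Ce^{-c|w|}\sup_{\gamma_w(U_{i_n})}|u| ,
\]
with constants depending on $s$. Define $F$ by declaring its increment over $I_w$ to be $\nu_w(1)$. An arc whose endpoints are endpoints of cylinders is a union of cylinders, boundedly many of each length. Therefore $F$ extends continuously.

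Split $I_w$ into cylinders of length $n$, and on each replace $u$ by one of its values. By \eqref{Dw} the total error is $O(e^{-cn})$, so
\[
\nu_w(u)=\int_{I_w}u\circ\Xi\,dF .
\]
In particular $F$ is not constant. Since $\nu_{iw}(1)=\nu_w(e^{sb_{\gamma_i}})$, equation \eqref{inv} holds for $\gamma_i$ on $f(I_i)$. Local validity of \eqref{inv} is preserved under composition and inversion.

Fix $\gamma$. Let $x$ avoid the countable set in (a), the $\Gamma$-orbits of the endpoints of the $I_i$, and the fixed points of nontrivial elements. By (a), $\gamma=\gamma_w\gamma_{w'}^{-1}$, with $x$ interior to $I_{w'}$ and $\gamma x$ interior to $I_w$. So \eqref{inv} holds near $x$. The continuous function $F\circ\gamma-\int e^{sb_\gamma}dF$ is thus locally constant off a countable set. Its range is countable, so it is constant.
\end{proof}

\section{Estimates along a deformation}\label{sec-growth}

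Let $p_\theta$, $0\leq\theta\leq1$, be a real analytic path in $\PP$, with determinants $Z_\theta$. These extend holomorphically to complex $\theta$ near $[0,1]$. We call the path \emph{$\epsilon$-slow} if
\[
\Bigl|\int\partial_\theta\tau_\theta\,d\mu_{j,\theta}\Bigr|\leq\epsilon\qquad(j=1,2,\ \ 0\leq\theta\leq1),
\]
and \emph{null} if these integrals vanish.

\begin{proposition}\label{growth}
For each compact $\KK\subset\PP$ and each $C_0$ there is $C_1$ with the following property. For any $\epsilon>0$, any $\epsilon$-slow path in $\KK$, and all $T$ sufficiently large in terms of $\epsilon$ and the path,
\[
\log|Z_{\theta+z/T}(s)|\leq C_1T\qquad\text{for }0\leq\theta\leq1,\ |z|\leq2/\epsilon,\ |s-iT|\leq C_0 .
\]
\end{proposition}

The point is that $C_1$ does not depend on $\epsilon$. For a constant path this is the bound $\exp(C|s|^\delta)$ of Guillop\'e--Lin--Zworski \cite{GLZ} and Christianson \cite{Chr}, with $\delta=1$. We use their covering of the limit set by complex balls of radius $O(1/T)$. We combine it with a time average of the weight, a device used by Sj\"ostrand \cite{Sj} for damped waves.

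\begin{proof}
Finitely many systems of balls $U_i$ serve for all of $\KK$. It is enough to bound $\limsup T^{-1}\log|Z|$ along sequences with $T\to\infty$ and $\theta\to\theta_0$. Below, $C$ and $c$ depend only on $\KK$ and $C_0$. Put $h=1/T$, $R=2/\epsilon$ and $\theta'=\theta+zh$. For complex $\theta'$, define $\Xi_{\theta'}(x)$ as the limit of the sets $\gamma_w(U_{i_n})$, where $w$ runs over the initial words of $x$. This also defines $\tau_{\theta'}$.

Let $\WW$ consist of the words $w$ for which $\Xi_\theta(I_w)$ has diameter at most $h$, and no proper prefix has this property. Their cylinders partition the subshift, and their lengths tend uniformly to infinity. By Lemma \ref{distortion},
\begin{equation}\label{mass}
m_\theta(I_w)\geq ch,\qquad w\in\WW .
\end{equation}
Choose $x_w$ in each cylinder. Let $V_w$ be the ball with centre $\Xi_{\theta'}(x_w)$ and radius $4h/(1-\kappa)$.

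If $w\in\WW$ and $iw$ is admissible, then by \eqref{contract} the word $iw$ has a prefix $w'\in\WW$. The difference $\Xi_\vartheta(ix_w)-\Xi_\vartheta(x_{w'})$ is holomorphic in $\vartheta$, and is $O(\kappa^{|w'|})$ on a fixed disc about $\theta_0$. Its norm is at most $h$ when $\vartheta=\theta$, and hence at most $2h$ when $\vartheta=\theta'$. Therefore $\gamma_i$ maps $V_w$ into the ball obtained by shrinking $V_{w'}$ by the factor $(1+\kappa)/2$.

Consider the operator on $\bigoplus_{w\in\WW}H^2(V_w)$ given by
\[
(\widetilde\LL u)_w=\sum_ie^{sb_{\gamma_i}}\,u_{w'}\circ\gamma_i .
\]
Closed paths in its graph correspond bijectively to periodic points of the subshift. So its traces are \eqref{trace}, and its determinant is $Z_{\theta'}(s)$.

Suppose the weight of one block has modulus at most $e^M$. Homogeneous polynomials of different degrees are orthogonal on a ball. Truncating Taylor series therefore bounds the $l$-th singular value of the block by $Ce^{M-cl^{1/D}}$. For this block $A$ we obtain
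\begin{equation}\label{block}
\log\det(1+|A|)\leq C(1+\max(M,0))^{D+1}.
\end{equation}

It remains to estimate the weights. Let $\phi=\partial_\theta\tau_\theta|_{\theta=\theta_0}$. The function $sb_{\gamma_i}$ oscillates by at most $C$ on $V_w$, and its value at the centre is $-s\tau_{\theta'}(ix_w)$. Hence
\[
\Re(sb_{\gamma_i})\leq(\Im z)\,\phi(ix_w)+C+o(1)\quad\text{on }V_w .
\]
Fix $n$, and put $\phi_n=S_n\phi/n$ and $\chi=\sum_{k<n}(1-\frac{k+1}n)\,\phi\circ f^k$. Then $\phi=\phi_n+\chi-\chi\circ f$. Conjugate $\widetilde\LL$ by the constants $e^{(\Im z)\chi(x_w)}$. This leaves the determinant unchanged and replaces $\phi(ix_w)$ by $\phi_n(ix_w)+o(1)$. Note also that $|\phi_n(ix_w)-\phi_n(x_w)|\leq2\|\phi\|_\infty/n$.

Rotfel'd's inequality gives $|\det(1-\sum A_k)|\leq\prod\det(1+|A_k|)$; see \cite{Simon}. Each row of $\widetilde\LL$ has boundedly many blocks. Thus \eqref{mass} and \eqref{block} give
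\[
\limsup\frac{\log|Z_{\theta'}(s)|}T\leq C\int\bigl(1+R|\phi_n|+2R\|\phi\|_\infty/n\bigr)^{D+1}dm_{\theta_0}.
\]
Now let $n\to\infty$. By the ergodic theorem, $\phi_n\to\int\phi\,d\mu_j$ almost everywhere for $m_j$. Since $R|\int\phi\,d\mu_j|\leq2$, the right side has limit at most $3^{D+1}C\,m_{\theta_0}(S)$.
\end{proof}

\section{Zeros near the imaginary axis}\label{sec-axis}

The next proposition is where the sign in Lemma \ref{positive} is used.

\begin{proposition}\label{axis}
Let $p_k\to p$ in $\PP$, with $p$ positive. Suppose that $Z_{p_k}(s_k)=0$, $\Re s_k>0$ and $s_k\to it$. Then $t=0$.
\end{proposition}

Assume that $t\neq0$. Let $F_k$ be the function given by Lemma \ref{boundary} for $(p_k,s_k)$, and write $P_k=F_k(x+2\pi)-F_k(x)$. A first subscript $k$ marks the objects attached to $p_k$. Normalize so that
\begin{equation}\label{normal}
\int_0^{2\pi}F_k\,dm_k=0,\qquad\int_0^{2\pi}|F_k|^2\,dm_k+|P_k|^2=1 .
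\end{equation}
We first show that $F_k$ tends to zero weakly. We then show that it tends to zero strongly, which contradicts \eqref{normal}.

\begin{lemma}\label{weak}
Along a subsequence, $P_k\to0$ and the following hold.
\begin{itemize}
\item[(i)] For $j=1,2$, $\int_x^{x'}uF_k\,dm_{k,j}\to0$, uniformly for $x,x'$ in a compact interval and $u$ in a compact set of continuous functions.
\item[(ii)] For each $\gamma$, $F_k\circ\gamma-e^{s_kb_{k,\gamma}}F_k\to0$ locally uniformly.
\end{itemize}
\end{lemma}
\begin{proof}
The measures $m_{k,j}$ converge to $m_j$, which has no atoms. Pass to a subsequence such that $P_k\to P$ and $F_km_{k,j}\to G_jm_j$ weakly, with $G_j\in L^2_{\rm loc}(m_j)$. By the Cauchy--Schwarz inequality, the integrals in (i) are equicontinuous in $x$ and $x'$. So they converge with the stated uniformity. We must show that $G_1=G_2=0$.

Put $W_{k}=e^{s_kb_{k,\gamma}}$. Integration by parts in \eqref{inv} gives
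\[
F_k\circ\gamma=W_kF_k-\int_0^xF_k\,dW_k+C_k ,
\]
and the constants $C_k$ are bounded by \eqref{normal}. We have $dW_k=\sum_jw_{k,j}\,dm_{k,j}$, with continuous densities which converge uniformly. The derivatives of $\gamma$ with respect to $m_{k,j}$ also converge uniformly. In the limit, with $W_\gamma=e^{itb_\gamma}$,
\begin{equation}\label{limit}
G_j\circ\gamma=W_\gamma G_j-H_\gamma\quad m_j\text{-a.e.},\qquad dH_\gamma=\sum_lG_l\,w_{\gamma,l}\,dm_l .
\end{equation}
The function $H_\gamma$ is continuous and does not depend on $j$.

We claim that $G_j$ has a continuous representative. Take a Lebesgue point $x_0$ of $G_j$, and cylinders $I_w$ shrinking to $x_0$ whose words all end in the same letter $i$. By bounded distortion, $G_j\circ\gamma_w\to G_j(x_0)$ in $L^1(I_i,m_j)$. On $I_i$ we have $|W_{\gamma_w}|=1$. Also $|w_{\gamma_w,l}|\leq C$ there, by the cocycle identity and Lemma \ref{distortion}. Thus $W_{\gamma_w}$ and $H_{\gamma_w}$ are equicontinuous on $I_i$, and they are bounded by \eqref{limit}. Passing to uniform limits in \eqref{limit} shows that $G_j$ agrees almost everywhere on $I_i$ with a continuous function. The translates of the interior of $I_i$ cover $S$, so the claim follows from \eqref{limit}.

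Now $G=G_1-G_2$ is continuous and periodic, and $G\circ\gamma=e^{itb_\gamma}G$. By minimality of the action, $|G|$ is constant. If $G\neq0$, then $tb_\gamma$ differs from $\arg G\circ\gamma-\arg G$ by a constant. So its oscillation on $S$ is bounded independently of $\gamma$. But $b_\gamma$ equals $-\ell(\gamma)$ at the attracting fixed point of $\gamma$, and is positive at the repelling one. Since $t\neq0$, we must have $G_1=G_2$.

By \eqref{limit} this common function satisfies $d(G_1\circ\gamma)=W_\gamma\,dG_1$. So on each $I_i$,
\[
dG_1=W_{\gamma_w}^{-1}\,d(G_1\circ\gamma_w)
\]
for every word $w$ ending in $i$. The functions $W_{\gamma_w}^{-1}$ have uniformly bounded variation, and the oscillation of $G_1$ on $I_w$ tends to zero as $|w|\to\infty$. Hence $G_1$ is constant and $P=0$. By \eqref{normal}, $G_1=0$. This proves (i), and $H_\gamma=0$ gives (ii).
\end{proof}

The second step is an application of Stokes' theorem. The splitting of a resonant $1$-form into an exact part and a more regular part is suggested by the argument of Dyatlov--Zworski \cite{DZ} at $s=0$.

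\begin{proof}[Proof of Proposition \ref{axis}]
We drop the index $k$. The symbol $o(1)$ denotes a quantity tending uniformly to zero along the subsequence of Lemma \ref{weak}. We may assume $\Im s\neq0$.

Let $\Gamma$ act on $\GG\times\RR$ by
\[
\gamma(x,y,r)=(\gamma x,\gamma y,r+b_\gamma^*(y)).
\]
By \eqref{gap} and \cite[Theorem 3.2]{Sam}, the action is proper and cocompact, and it is so uniformly near $p$. Use $m$ as the coordinate $x$ and $m^*$ as the coordinate $y$. The action is then locally bi-Lipschitz, and the quotient $M$ is a closed oriented Lipschitz $3$-manifold. By \eqref{Phi}, the form
\[
\alpha=dr-\Phi_y\,dy
\]
descends to $M$. Both $\alpha$ and $d\alpha=-\Phi_{xy}\,dx\wedge dy$ are bounded. By Lemma \ref{positive}, we can orient $M$ so that
\begin{equation}\label{vol}
\vol:=\alpha\wedge d\alpha=\sum_ja_jk_j\,dm_j\,dm_j^*\,dr\geq0 .
\end{equation}
This measure is invariant under translation in $r$.

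Put $K=e^{-s\Phi}$ and $\nabla=d-s\alpha\wedge$. By \eqref{Phi} and \eqref{inv}, the expression $e^{sr}K(x,y)\,dF(x)$ is $\Gamma$-invariant. We integrate it locally. Cover $M$ by finitely many small boxes $B$, each a product of three intervals. Take a subordinate Lipschitz partition of unity $\psi_B$. The boxes, the elements of $\Gamma$ involved in their overlaps, and the Lipschitz constants can all be chosen independently of large $k$.

On $B$, let $\mathbb E$ denote the $m$-average over $x_0$ in the first interval. Define
\begin{align*}
\varphi_B&=e^{sr}\,\mathbb E\int_{x_0}^xK(x',y)\,dF(x'),\\
\beta_B&=se^{sr}\Bigl(\mathbb E\int_{x_0}^x\bigl(\Phi_y(x,y)-\Phi_y(x',y)\bigr)K(x',y)\,dF(x')\Bigr)dy .
\end{align*}
Thus $\beta_B$ is the part of $\nabla\varphi_B$ in the variables $(y,r)$. Integrate by parts in $x'$. The integrand of $\beta_B$ vanishes at $x'=x$. Moreover $\Phi_y$ is a combination, with bounded coefficients depending only on $y$, of the continuous arclength derivatives of the $\Phi_j$. So Lemma \ref{weak}(i) gives
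\begin{equation}\label{small}
\varphi_B=e^{sr}KF+o(1),\qquad\beta_B=o(1).
\end{equation}
The coefficient of $\beta_B$ is Lipschitz in $x$, with derivative $s\Phi_{xy}\varphi_B$. Therefore
\begin{equation}\label{local}
\nabla\beta_B=-s\varphi_B\,d\alpha .
\end{equation}

On an overlap, $\varphi_B-\varphi_{B'}$ is locally independent of $x$. It is therefore Lipschitz, and $\nabla(\varphi_B-\varphi_{B'})=\beta_B-\beta_{B'}$. It is $o(1)$ by \eqref{small} and Lemma \ref{weak}(ii). Set
\[
\varphi=\sum_B\psi_B\varphi_B,\qquad\beta=\beta_{B'}+\nabla(\varphi-\varphi_{B'})\quad\text{on }B' .
\]
The form $\beta$ is globally defined, and
\[
\beta=\sum_B\psi_B\beta_B+\sum_B(\varphi_B-\varphi_{B'})\,d\psi_B=o(1).
\]
For Lipschitz $u$ we have $\nabla\nabla u=-su\,d\alpha$. Together with \eqref{local} this gives
\begin{equation}\label{structure}
d\beta=s\,\alpha\wedge\beta-s\varphi\,d\alpha,\qquad\beta(\partial_r)=(\partial_r-s)\varphi .
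\end{equation}

For each $k$, the forms $\beta$ and $d\beta$ are bounded. Such forms are flat in the sense of Whitney \cite{Whitney}, so they obey the Leibniz rule and Stokes' theorem on $M$. Applying these to $\bar\beta\wedge\beta$ shows that $\int_M\bar\beta\wedge d\beta$ is real. By \eqref{structure} this integral equals $s(E_1-E_2)$, where
\[
E_1=\int_M\bar\beta\wedge\alpha\wedge\beta,\qquad E_2=\int_M\varphi\,\overline{\beta(\partial_r)}\ \vol .
\]
The number $E_1$ is purely imaginary. Write $\|\cdot\|$ for the norm in $L^2(\vol)$. Since $\int\partial_r|\varphi|^2\,\vol=0$, we have $\Re E_2=-(\Re s)\|\varphi\|^2$. Hence
\[
0=\Im\bigl(s(E_1-E_2)\bigr)=(\Re s)\bigl(\Im E_1-\Im E_2+(\Im s)\|\varphi\|^2\bigr).
\]
We may divide by $\Re s>0$. Since $\beta=o(1)$, we get $|\Im s|\,\|\varphi\|^2\leq o(1)(1+\|\varphi\|)$. As $t\neq0$, it follows that $\|\varphi\|\to0$.

On the other hand, $\varphi=e^{sr}KF+o(1)$ on each box, and on each fixed translate of a box by Lemma \ref{weak}(ii). The first intervals of finitely many translates cover $S$. Because $a_1$ and $a_2$ are both positive, \eqref{vol} now gives $\int_0^{2\pi}|F|^2dm\to0$. This contradicts \eqref{normal}, since $P_k\to0$.
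\end{proof}

\section{Counting Zeros in the Half-Plane}\label{sec-count}

Write $N_\theta$ for the counting function of $p_\theta$. By Lemma \ref{same}, it counts the zeros of $Z_\theta$.

\begin{proposition}\label{transport}
For each compact $\KK\subset\PP$ there is $C$ such that every $\epsilon$-slow path of positive points of $\KK$ satisfies
\[
\limsup_{T\to\infty}\frac{|N_1(T)-N_0(T)|}{T^2}\leq C\epsilon .
\]
In particular, $N_1(T)=N_0(T)+o(T^2)$ along a null path of positive points.
\end{proposition}
\begin{proof}
Choose $\sigma_1\geq1$ so that $|Z-1|\leq\frac12$ for $\Re s\geq\sigma_1$, throughout $\KK$. Apply Proposition \ref{growth} with $z=0$, and then Lemma \ref{jensen} to a disc centred at $\sigma_1+iT$. For large $T$ we find the following. The rectangle $[0,\sigma_1]\times[T,T+1]$ contains at most $CT$ zeros of $Z_\theta$. The argument of $Z_\theta$ changes by at most $CT$ along any zero-free horizontal segment in it. Finally,
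\begin{equation}\label{L1}
\int_T^{T+1}\bigl|\log|Z_\theta(\sigma+it)|\bigr|\,dt\leq CT,\qquad0\leq\sigma\leq\sigma_1 .
\end{equation}

Fix such a $T$. By Proposition \ref{axis} and compactness, there is $\sigma\in(0,1)$ such that no $Z_\theta$ vanishes in $0<\Re s\leq\sigma$, $1\leq\Im s\leq T+1$. Let $\Theta(\theta,t)$ be a continuous branch of $\arg Z_\theta(\sigma+it)$ on $[0,1]\times[1,T+1]$. For $\theta=0,1$, and for almost all $t_0\in[1,2]$ and $t\in[T,T+1]$, the argument principle gives
\begin{equation}\label{argument}
2\pi N_\theta(T)=\Theta(\theta,t_0)-\Theta(\theta,t)+O(T).
\end{equation}

Divide $[0,1]$ into at most $\epsilon T+1$ intervals of length at most $1/(\epsilon T)$. For the interval starting at $\theta$, apply Lemma \ref{jensen} to $z\mapsto Z_{\theta+z/T}(\sigma+it)$ on $|z|\leq2/\epsilon$. By Proposition \ref{growth}, $\Theta(\cdot,t)$ changes across this interval by at most $C(T+|\log|Z_\theta(\sigma+it)||)$. Summing over the intervals and using \eqref{L1}, we obtain
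\[
\int_T^{T+1}|\Theta(1,t)-\Theta(0,t)|\,dt\leq C(\epsilon T+1)T .
\]
At bounded heights, $Z_\theta(s)$ is bounded for $\theta$ in a fixed complex neighbourhood of $[0,1]$. The same argument then gives $\int_1^2|\Theta(1,t_0)-\Theta(0,t_0)|\,dt_0=O(1)$, uniformly in $\sigma$. Subtract the two cases of \eqref{argument} and average over $t_0$ and $t$.
\end{proof}

It remains to find suitable paths to the Fuchsian locus. If $\ell$ is $\lambda$ times a hyperbolic length function, then \eqref{selberg} gives
\begin{equation}\label{scaled}
N(T)\sim(g-1)\lambda^2T^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{hitchin}]
After a conjugation, we can join $\rho$ by a real analytic path $\rho_\theta$ of Hitchin representations to the composition of a Fuchsian representation with the irreducible representation of $\mathrm{PSL}_2(\RR)$. Put
\[
V(\theta)=\vol_L(\rho_\theta),\qquad J(\theta,\theta')=i(\omega_{\rho_\theta},\omega_{\rho_{\theta'}})/V(\theta).
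\]
By Lemma \ref{intersection}, $J$ is analytic. The intersection form is symmetric, so $V(\theta')/V(\theta)=J(\theta,\theta')/J(\theta',\theta)$. Thus $V$ is analytic too. Since $J(\theta,\theta)=1$, differentiation at $\theta'=\theta$ gives $V'/V=2\,\partial_{\theta'}J$.

Let $a(\theta)=(V(0)/V(\theta))^{1/2}$ and $p_\theta=(\rho_\theta,\rho_\theta^*,a,a)$. By Lemma \ref{intersection}, both integrals $\int\partial_\theta\tau_\theta\,d\mu_j$ are multiples of $a'+a\,\partial_{\theta'}J=0$. So the path is null.

At its endpoint, $\ell$ is $(d-1)a(1)$ times a hyperbolic length function, and $V(1)=2\pi^2(d-1)^2(g-1)$. Proposition \ref{transport} and \eqref{scaled} give
\[
N_0(T)\sim(g-1)(d-1)^2\,\frac{V(0)}{V(1)}\,T^2=\frac{\vol_L(\rho)}{2\pi^2}\,T^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ads}]
Write $I(\rho_1,\rho_2)=\cosh2u$. The case $u=0$ is \eqref{selberg}, so assume $u>0$. Let $\sigma_\theta$ be a real analytic path of Fuchsian representations with $\sigma_0=\rho_2$ and $\sigma_1=\rho_1$. Put $I(\rho_1,\sigma_\theta)=\cosh v(\theta)$ with $v\geq0$. Then $v(0)=2u$ and $v(1)=0$. Let $\theta_*$ be the first time at which $v=u$. For $\theta\leq\theta_*$ set
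\[
p_\theta=(\rho_1,\sigma_\theta,a_1,a_2),\qquad a_1=2\cosh^2u-\sinh2u\coth v,\quad a_2=\frac{\sinh2u}{\sinh v}.
\]
The weights are $(1,1)$ at $\theta=0$, they are positive for $\theta<\theta_*$, and they are $(0,2\cosh u)$ at $\theta_*$.

We check that this path is null. For $d=2$, Lemma \ref{intersection} reads
\[
\int\tau_{\rho'}\,d\mu_\rho=I(\rho,\rho')\int\tau_\rho\,d\mu_\rho .
\]
The function $I(\rho,\cdot)$ has a minimum at $\rho$, so its derivative vanishes there. Consequently $\int\partial_\theta\tau_\theta\,d\mu_1$ and $\int\partial_\theta\tau_\theta\,d\mu_2$ are multiples of
\[
(a_1+a_2\cosh v)'\qquad\text{and}\qquad a_1'\cosh v+a_2'
\]
respectively. Both vanish by the formulas for $a_1$ and $a_2$.

Fix $\theta_0<\theta_*$. Follow the null path up to $\theta_0$. Then keep the weights and the second representation fixed, and move the first one along $\sigma$ from $\rho_1$ to $\sigma_{\theta_0}$. This second path consists of positive points and is $Ca_1(\theta_0)$-slow. It ends at a point where $\ell$ is $\frac12(a_1+a_2)$ times a hyperbolic length function.

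All these paths lie in one compact subset of $\PP$, independent of $\theta_0$. By Proposition \ref{transport} and \eqref{scaled},
\[
\limsup_{T\to\infty}\Bigl|\frac{N(T)}{T^2}-(g-1)\Bigl(\frac{a_1(\theta_0)+a_2(\theta_0)}2\Bigr)^2\Bigr|\leq Ca_1(\theta_0).
\]
Letting $\theta_0\to\theta_*$ gives $N(T)/T^2\to(g-1)\cosh^2u$, and $\cosh^2u=\frac12(1+I(\rho_1,\rho_2))$.
\end{proof}

\section{Final Comments}

The two theorems have the same form. If $\omega$ is the current whose intersection numbers with closed curves are the lengths $\ell$, then
\[
N(T)\sim\frac{i(\omega,\omega)}{2\pi^2}\,T^2 .
\]
In Theorem \ref{ads} this current is $\frac12(\omega_{\rho_1}+\omega_{\rho_2})$. The proof of Proposition \ref{transport} also gives the bound $O(T)$ for the number of zeros in a window of height one, and the theorems show that this order cannot be lowered.

Our argument gives no rate for the remainder, and it does not locate the real parts of the zeros inside the half-plane. Nor does it apply to quasi-Fuchsian groups acting on hyperbolic $3$-space, or to Schottky groups. In the first case the limit set is not rectifiable and there is no analogue of Lemma \ref{positive}. In the second there is no closed manifold $M$ on which to use Stokes' theorem.

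\appendix
\section{}

We record the classical estimate on holomorphic functions which was used in \S\ref{sec-count}.

\begin{lemma}\label{jensen}
Let $G$ be holomorphic near $\{|z|\leq2R\}$, with $\log|G|\leq M$ there and $G(0)\neq0$. Put $\Lambda=1+M-\log|G(0)|$, and let $\mathcal I$ be a line segment in $\{|z|\leq R\}$. There is an absolute constant $C$ such that $G$ has at most $C\Lambda$ zeros in $|z|\leq3R/2$, and
\[
\int_{\mathcal I}(M-\log|G|)\,|dz|\leq CR\Lambda .
\]
If $G$ has no zero on $\mathcal I$, its argument changes by at most $C\Lambda$ along $\mathcal I$.
\end{lemma}
\begin{proof}
Rescale so that $R=1$. The first claim is Jensen's inequality. Let $B$ be the Blaschke product, for the disc of radius $2$, formed from the zeros in $|z|\leq3/2$. Then $M-\log|G/B|$ is nonnegative and harmonic in $|z|<3/2$, and is at most $\Lambda$ at the origin. By Harnack's inequality, this function and its gradient are $O(\Lambda)$ on the unit disc. Each factor of $B$ contributes $O(1)$ to the integral and to the change of argument.
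\end{proof}

\end{document}
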